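\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hypothesis}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Microlocality of the HUM control]{Microlocality of the HUM control for the wave equation in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

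\begin{document}

\begin{abstract}
We study the control of minimal $L^2$ norm for the wave equation in a smooth bounded domain, acting in the interior or on the boundary. We show that if the geometric control condition holds and no line touches the boundary to infinite order, then the wave generating the control has exactly the singularities of the uncontrolled solution. This proves a conjecture of Lebeau and Nodet, and it gives local regularity and local convergence rates for the controls of rough data. The proof rests on a H\"older stability estimate for the billiard flow, valid through glancing points of every finite order, and on an Egorov theorem with a power remainder.
\end{abstract}

\maketitle

\section{Introduction}

Let $T>0$ and let $\Omega\subset\R^n$, $n\geq2$, be a bounded domain with smooth boundary and exterior unit normal $\nu$. Fix a non-negative function $\chi\in C^\infty(\R\times\overline\Omega)$ that vanishes for $t\notin[0,T]$, and write $\Box=\p_t^2-\Delta$. We are interested in the interior control system
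\begin{equation}\label{int}
\Box u=\chi U,\qquad u|_{\p\Omega}=0,\qquad (u,\p_tu)|_{t=0}=(g_0,g_1)\in H^1_0(\Omega)\times L^2(\Omega),
\end{equation}
and in the boundary control system
\begin{equation}\label{bd}
\Box u=0,\qquad u|_{\p\Omega}=\chi\,\p_\nu U,\qquad (u,\p_tu)|_{t=0}=(g_0,g_1)\in L^2(\Omega)\times H^{-1}(\Omega).
\end{equation}

\emph{The Hilbert Uniqueness Method} (HUM) of Lions \cite{Lions} looks for a solution of
\begin{equation}\label{dual}
\Box U=0\quad\text{in }\R\times\Omega,\qquad U|_{\p\Omega}=0,
\end{equation}
for which $u$ is at rest at time $T$. We denote this solution by $U_*$ and the corresponding state by $u_*$. It gives the null control of minimal weighted $L^2$ norm. We write $u_\circ$ for the uncontrolled wave, that is, the solution with the same initial data and $U=0$.

We ask where the control is singular. Convergence rates for numerical controls, such as those of Burman, Feizmohammadi and Oksanen \cite{BFO}, are deduced from the global smoothness of $U_*$, and this requires globally smooth data. If the data have a singularity somewhere, the global theory does not prevent the control from being rough everywhere. We will prove that $U_*$ has exactly the singularities of $u_\circ$. For interior control this was conjectured by Lebeau and Nodet \cite{LN}. To our knowledge it has remained open, and so has its analogue for boundary control.

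\subsection{Generalized rays and observability}

Let $r$ be the signed distance to $\p\Omega$, positive in $\Omega$. In a collar of the boundary we use normal coordinates $x=(r,y)$, with dual variables $\xi=(\zeta,\eta)$, and we set $z=(y,\eta)\in T^*\p\Omega$. Then $|\xi|^2=\zeta^2+q(r,z)$, and the flow of $H=\xi\cdot\nabla_x$ reads
\begin{equation}\label{flow}
\dot r=\zeta,\qquad \dot\zeta=F(r,z),\qquad \dot z=Y(r,z),
\end{equation}
where $F=-\frac12\p_rq$ and $Y$ is the Hamilton field of $\frac12q(r,\cdot)$. We write $Y_0=Y(0,\cdot)$, and $\mathcal R$ for the reflection $\zeta\mapsto-\zeta$.

\begin{hypothesis}[Finite order of contact]\label{h1}
No line has contact of infinite order with $\p\Omega$. Equivalently \cite[Section 24.3]{H}, for each $z$ with $\eta\ne0$ there is $k\geq0$ such that $Y_0^kF(0,z)\neq0$.
\end{hypothesis}

This holds, for example, when $\p\Omega$ is analytic. Let $\Sigma=\overline\Omega\times S^{n-1}$, and let $\Sigma_b$ be the compact space obtained by identifying $\rho$ with $\mathcal R\rho$ over $\p\Omega$. Under Hypothesis~\ref{h1}, each $\rho\in\Sigma_b$ is the initial point of a unique generalized bicharacteristic, which depends continuously on $\rho$ \cite[Section 24.3]{H}. Its position at time $t$ is denoted by $\gamma_\rho(t)$, and we call $t\mapsto(t,\gamma_\rho(t))$ the ray of $\rho$.

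We write $\WF_b$ for the wave front set up to the boundary. It has no points over an open subset of $\R\times\overline\Omega$ exactly when the distribution is smooth there. It is not enlarged by $\p_t$ or by smooth factors, and it contains the wave front sets of the boundary traces.

\begin{thm}[{\cite{MS}, \cite[Theorem 24.5.3]{H}}]\label{ms}
Let $u$ be an extendible distribution on $\R\times\Omega$ such that $\Box u$ is normally regular at the boundary. Outside $\WF_b(\Box u)\cup\WF(u|_{\R\times\p\Omega})$, the set $\WF_b(u)$ is characteristic and is a union of maximal arcs of generalized bicharacteristics.
\end{thm}

Normal regularity holds for solutions of the homogeneous wave equation and for their smooth multiples. These are the only sources that we use.

\begin{hypothesis}[Observability]\label{h2}
For \eqref{int}, respectively \eqref{bd}, the solutions of \eqref{dual} satisfy
\[
\|(U,\p_tU)|_{t=0}\|^2_{L^2\times H^{-1}}\leq C\iint\chi|U|^2,
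\qquad
\|(U,\p_tU)|_{t=0}\|^2_{H^1_0\times L^2}\leq C\iint\chi|\p_\nu U|^2.
\]
\end{hypothesis}

Hypothesis~\ref{h2} is equivalent to exact controllability. It follows from the geometric control condition \cite{BLR,LLTT}, which asks that every ray meet $\{\chi>0\}$, at a non-diffractive boundary point in the case of \eqref{bd}.

\subsection{Previous literature}

Dehman and Lebeau \cite{DL} proved that the HUM operator, which sends the data to $U_*$, preserves global Sobolev regularity and localization in frequency. Ervedoza and Zuazua \cite{EZ} obtained the regularity statement in an abstract setting that includes boundary control. These results underlie the error estimates in \cite{EZ2,BFO,BFMO}. On a manifold without boundary more is shown in \cite{DL}: by Egorov's theorem the controllability Gramian is an elliptic pseudodifferential operator, and hence so is its inverse.

In a domain with boundary the Gramian is not pseudodifferential. Theorem~\ref{ms} shows that it does not enlarge wave front sets, but this property need not pass to an inverse. Lebeau and Nodet \cite{LN} computed interior controls by a spectral Galerkin method and observed that they are well localized. They conjectured that the HUM operator is microlocal when $\chi$ is smooth, the geometric control condition holds, and the rays have finite order of contact.

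Defect measures \cite{GL,BL} describe the Gramian up to an error $o(1)$ at high frequency. To invert it microlocally we need an error that decays like a power of the frequency, uniformly over all rays. This includes rays that glide along the boundary, reflect arbitrarily many times, or pass near degenerate tangencies, where no parametrix is available in general. Propositions~\ref{stab} and~\ref{egorov} provide such estimates.

We borrow several ideas. The commutator identity with a boundary term, and the reduction to symbols of degree one in $\zeta$, come from \cite{MS,GL,BL}. The energy used near a gliding ray is related to the uniqueness proof for generalized bicharacteristics in \cite{MS,H}. That the billiard map near a convex wall is close to a flow goes back to Lazutkin \cite{La}. The smoothing of a value function by averaging its translates is Krylov's method of shaking the coefficients \cite{K}.

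\subsection{Outline of the paper}

In Section~\ref{s:main} we introduce the Gramian and state the main theorem (Theorem~\ref{main}). Section~\ref{s:rays} contains the stability estimate for approximate rays (Proposition~\ref{stab}). In Section~\ref{s:egorov} it is converted into an Egorov theorem (Proposition~\ref{egorov}). Section~\ref{s:proof} derives a commutator estimate (Proposition~\ref{comm}) and proves the main theorem. We close in Section~\ref{s:remarks} with a consequence for the billiard flow and some remarks.

\section{The Gramian}\label{s:main}

Let $A$ be the square root of the Dirichlet Laplacian $-\Delta$. Let $\cH^s$, $s\in\R$, be the scale of domains of $A^s$, and let $\cH^\infty$ be their intersection. We set
\[
S(t)=e^{-itA},\qquad \mathbf S(t)=\operatorname{diag}(S(t),S(-t)),\qquad E_j=1_{[j,j+1)}(A),\quad j\geq0.
\]
Let $\cC=I$ for \eqref{int} and $\cC=\p_\nu A^{-1}$ for \eqref{bd}. In both cases $f\mapsto\cC S(t)f$ is bounded from $L^2(\Omega)$ to $L^2$ of any bounded time cylinder \cite{LLT}. The Gramian is the bounded operator
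\[
\mathbf G=\begin{pmatrix}G&G'\\ G'^*&\overline G\end{pmatrix},\qquad
G=\int S(-t)\cC^*\chi\,\cC S(t)\,dt,\qquad
G'=\int S(-t)\cC^*\chi\,\cC S(-t)\,dt .
\]
Hypothesis~\ref{h2} says that $\mathbf G\geq c>0$, and so also $G\geq c$.

Put $g_\pm=g_1\mp iAg_0$, so that $2\p_tu_\circ=S(t)g_++S(-t)g_-$. Duhamel's formula for $\p_tu\mp iAu$ shows that the interior control is given by
\begin{equation}\label{hum}
U_*=S(t)\phi_++S(-t)\phi_-,\qquad \mathbf G(\phi_+,\phi_-)=-(g_+,g_-).
\end{equation}
For \eqref{bd}, the function $A^{-1}u$ solves the wave equation with source $\cC^*\chi\,\cC(-AU)$. Thus \eqref{hum} holds with $U_*$ replaced by $-AU_*$ and $g_\pm$ by $A^{-1}g_\pm$.

We also need the interior Gramians with arbitrary weights,
\[
G_a=\int S(-t)\,a(t,\cdot)\,S(t)\,dt,\qquad a\in C_c^\infty(\R\times\overline\Omega).
\]
We call an operator $X$ on $L^2(\Omega)$ \emph{regular} if $X(\tau)=S(-\tau)XS(\tau)$ is smooth in the operator norm, and we use the same term for matrices, with $\mathbf S$ in place of $S$. Products and inverses of regular operators are regular. Gramians are regular, since conjugation only translates the weight in time. The next lemma is essentially in \cite{DL}.

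\begin{lem}\label{band}
If $X$ is regular, then $\|E_jXE_k\|\leq C_N\langle j-k\rangle^{-N}$ for all $N$, where $C_N$ depends only on bounds for the derivatives of $X(\tau)$. In particular $X$ is bounded on each $\cH^s$. The off-diagonal entries of a regular matrix map $L^2(\Omega)$ to $\cH^\infty$.
\end{lem}

\begin{proof}
Take a Schwartz function $\varphi$ with $\int\varphi(\tau)e^{i\tau\sigma}d\tau=1$ for $|\sigma|\leq2$. Then
\[
E_jXE_k=\int\varphi(\tau)e^{-i(j-k)\tau}E_jX(\tau)E_k\,d\tau .
\]
Integrate by parts and apply Schur's test. For an off-diagonal entry, $j-k$ is replaced by $\pm(j+k)$.
\end{proof}

For $f\in\bigcup_s\cH^s$, the set $\WF_b(S(t)f)$ lies in one half of the characteristic set and is a union of generalized bicharacteristics. We identify it with a closed set $\WF(f)\subset\Sigma_b$. This set is empty exactly when $f\in\cH^\infty$. Also $\WF(Af)=\WF(f)$, because $\p_t$ is elliptic on the characteristic set. We say that an operator $B$ is \emph{carried} by a closed set $Z\subset\Sigma_b$ if
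\[
\WF(Bf)\subset\WF(f)\cap Z\qquad\text{for all }f\in L^2(\Omega).
\]
Let $Z(a)$ be the closed set of those $\rho$ whose ray meets $\supp a$.

\begin{lem}\label{carried}
The operator $G_a$ is carried by $Z(a)$, and $G$ is carried by $\Sigma_b$.
\end{lem}

\begin{proof}
Let $v$ solve $\Box v=aS(t)f$ with Dirichlet conditions and $v=0$ for $t\ll0$. By Theorem~\ref{ms}, $\WF_b(v)$ lies on the bicharacteristics issued from $\WF(f)\cap Z(a)$. For large $t$ we have $2\p_tv=S(t)G_af+S(-t)f'$, where $f'\in\cH^\infty$ by Lemma~\ref{band}. This proves the first claim, and the second for \eqref{int}. For \eqref{bd}, take $\Box v=0$ with boundary value $\chi\,\cC S(t)f$. Then $2iv=S(t)Gf$ for large $t$, up to a smooth function, and we argue in the same way.
\end{proof}

We can now state the main theorem. The state $u_*$ is regarded as a solution for all $t\in\R$.

\begin{thm}\label{main}
Suppose that Hypotheses~\ref{h1} and~\ref{h2} hold, for the interior or for the boundary control system. Then:
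\begin{itemize}
\item[(i)] $\WF(G^{-1}f)=\WF(f)$ for all $f\in L^2(\Omega)$.
\item[(ii)] $\WF_b(U_*)=\WF_b(u_\circ)$ and $\WF_b(u_*)\subset\WF_b(u_\circ)$ for all initial data.
\item[(iii)] For the interior system, for any relatively open $\cO\subset\R\times\overline\Omega$ and any $s\geq0$,
\[
U_*\in H^s_{loc}(\cO)\quad\text{if and only if}\quad \p_tu_\circ\in H^s_{loc}(\cO).
\]
\end{itemize}
\end{thm}

It follows that the control of rough data can be computed at a high rate wherever the uncontrolled wave is regular. Consider the Galerkin method of \cite{LN} for \eqref{int}. With $P_\Lambda=1_{[0,\Lambda]}(A)$, it finds $\phi^\Lambda=P_\Lambda\phi^\Lambda$ such that $P_\Lambda\mathbf G\phi^\Lambda=-P_\Lambda(g_+,g_-)$, and sets $U^\Lambda=S(t)\phi_+^\Lambda+S(-t)\phi_-^\Lambda$.

\begin{cor}\label{galerkin}
Under the hypotheses of Theorem~\ref{main}, let $\varphi\in C_c^\infty(-1,1)$ be even and equal to one near $0$. If the data have finite energy and $\p_tu_\circ\in H^s_{loc}(\cO)$, then for each compact $\cO'\subset\cO$
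\[
\|\varphi(A/\Lambda)U^\Lambda-U_*\|_{L^2(\cO')}=O(\Lambda^{-s}),\qquad\Lambda\to\infty.
\]
\end{cor}

\section{A stability estimate for approximate rays}\label{s:rays}

\begin{defn}
A $\delta$-ray is a curve $\rho(t)=(x(t),\xi(t))$ with $r\geq-\delta$ that is Lipschitz apart from finitely many jumps and satisfies $|\dot\rho-H(\rho)|\leq\delta$. At a jump, which may occur at the initial time, we require that $|r|\leq\delta$ and $\zeta<0$, and $\rho$ is replaced by $\mathcal R\rho$.
\end{defn}

A $\delta$-ray is also a $\delta'$-ray for $\delta'\geq\delta$. For small $\delta$, a $\delta$-ray of any given length starts from each point with $r\geq-\delta$. To construct one, add $\frac\delta2\nabla r$, cut off to the collar, to $\dot x$, and reflect whenever $r\leq0$ and $\zeta\leq-\frac\delta2$. Then $\dot r\geq0$ where $r\leq0$, and successive reflections are at least $c\delta$ apart in time.

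We compare two points by
\[
d(\rho,\rho')=\min\{|\rho-\rho'|,\ |r|+|r'|+|\rho-\mathcal R\rho'|\},
\]
where the second entry is used only in the collar. The aim of this section is the following.

\begin{prop}\label{stab}
Suppose that Hypothesis~\ref{h1} holds and let $T_1>0$. There are $C,\alpha,\delta_0>0$ with the following property. Let $\delta\leq\delta_0$, and let $\rho,\rho'$ be $\delta$-rays on an interval $I$ of length at most $T_1$, such that $\frac14\leq|\xi|\leq4$ and $d(\rho,\rho')\leq\delta$ at the initial time. Then $d(\rho,\rho')\leq C\delta^\alpha$ on $I$, and for smooth compactly supported $b$,
\begin{equation}\label{action}
\int_I|b(t,\rho(t))-b(t,\rho'(t))|\,dt\leq C\|b\|_{C^1}\delta^\alpha.
\end{equation}
\end{prop}

Near the boundary we replace $z$ by $w=\exp(-tY_0)z$. In a chart, \eqref{flow} then takes the form
\begin{equation}\label{model}
\dot r=\zeta,\qquad\dot\zeta=F(t,r,w),\qquad\dot w=rW(t,r,w),\qquad w\in\R^{2n-2}.
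\end{equation}
We study \eqref{model} with $(F,W)$ in a bounded subset $\mathcal F$ of $C^\infty(\R^{2n})$, and the constants may depend on $\mathcal F$. A \emph{$\delta$-path} is defined like a $\delta$-ray, with an error of at most $\delta$ in each equation of \eqref{model}. For paths we use
\[
d=|w-w'|+\min\{|r-r'|+|\zeta-\zeta'|,\ |r|+|r'|+|\zeta+\zeta'|\}.
\]
Along a path $r$, $w$ and $|\zeta|$ are Lipschitz, and the derivative of $|\zeta|$ is at most $|F|+\delta$ in absolute value. Moreover,
\begin{equation}\label{dist}
|r-r'|\leq d-\big||\zeta|-|\zeta'|\big|-|w-w'|\leq|r|+|r'|.
\end{equation}

We begin with the case of essentially one reflection.

\begin{lem}\label{one}
Let two $\delta$-paths stay in a bounded set for a time at most one, and let $d\leq\delta$ initially. Suppose that $F\geq0$ along both paths, or that $|\zeta|\geq c>0$ along both paths. Then $d\leq C\delta^{1/2}$ for small $\delta$.
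\end{lem}

\begin{proof}
Let $t_1$ be the first time at which $\min(r,r')\leq2\delta$. Before $t_1$ there is no reflection, and Gronwall's inequality gives $d\leq C\delta$. Hence
\begin{equation}\label{entry}
|r|+|r'|+\big||\zeta|-|\zeta'|\big|+|w-w'|\leq C\delta\qquad\text{at }t_1.
\end{equation}
Up to the time $t_2=t_1+\delta^{1/2}$ the same sum, and so $d$, is at most $C\delta^{1/2}$.

Suppose that $\zeta(t_2)<-C'\delta^{1/2}$ with $C'$ large. Jumps only make $\zeta$ positive, so $\zeta\leq-\frac12C'\delta^{1/2}$ on $[t_1,t_2]$. This forces $r(t_2)<-\delta$, which is impossible. The same holds for $\zeta'$. Thus at $t_2$ we have $\zeta,\zeta'\geq-C\delta^{1/2}$ and $|\zeta-\zeta'|\leq C\delta^{1/2}$.

If $|\zeta|\geq c$, there are no further reflections. If $F\geq0$, then $\dot\zeta\geq-\delta$ between reflections and $\zeta>0$ after each of them, so the jumps after $t_2$ sum to at most $C\delta^{1/2}$. In both cases we conclude by Gronwall's inequality.
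\end{proof}

Now fix $k\geq0$, write $F_i(t,w)=\p_t^iF(t,0,w)$, and measure the distance to a tangency of order $k$ by
\[
\lambda=|r|^{1/(k+2)}+|\zeta|^{1/(k+1)}+\sum_{i<k}|F_i(t,w)|^{1/(k-i)}.
\]
For $0<\sigma\leq1$ consider the rescaling
\begin{equation}\label{scale}
t=t_0+\sigma\hat t,\qquad r=\sigma^{k+2}\hat r,\qquad\zeta=\sigma^{k+1}\hat\zeta,\qquad w=w_0+\sigma^k\hat w.
\end{equation}
It preserves the form of \eqref{model}, with coefficients $\sigma^{-k}F$ and $\sigma^3W$. It divides $\lambda$ by $\sigma$, and it turns $\delta$-paths into $\sigma^{-k-2}\delta$-paths. If $(t_0,w_0)$ stays bounded and $|F_i(t_0,w_0)|\leq C\sigma^{k-i}$ for $i<k$, then by Taylor's formula the rescaled coefficients again form a bounded family.

The next lemma describes the motion before and after such a tangency.

\begin{lem}\label{outer}
Let $c_0,R>0$. There are $K,N\geq1$ and $0<\ell_*<\frac12$ such that the following holds. Let $\rho$ be a $\delta$-path on an interval $I$ with $0\in I\subset[-\ell_*,\ell_*]$. Put $\kappa=F_k(0,w(0))/k!$, and suppose that
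\[
|w(0)|\leq R,\qquad|\kappa|\geq c_0,\qquad\lambda(0)\leq\ell\leq\ell_*,\qquad\delta\leq\ell^N.
\]
Let $J$ be a component of $I\cap\{|t|\geq K\ell\}$. Then:
\begin{itemize}
\item[(i)] $\lambda\leq C(\ell+|t|)$ and $|w-w(0)|\leq C(\ell+|t|)^{k+2}$ on $I$.
\item[(ii)] If $\kappa t^k>0$ on $J$, then $F>0$ along $\rho$ on $J$. If $\kappa t^k<0$ on $J$, then $|r|+|\zeta|\leq C\ell^{1/2}$ on $J$.
\item[(iii)] If $\rho'$ is a $\delta$-path on $J$ and $d\leq\delta$ at the left end of $J$, then $d\leq\delta^{1/8}$ on $J$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $w(0)=0$, and we take $N\geq2k+2$.

\emph{Step 1: growth.} Taylor's formula gives $|F(t,0,0)|\leq C(\ell+|t|)^k$. By Gronwall's inequality, $|r|+|\zeta|+|w|\leq C(\ell+|t|)^{k+1}$. One more integration gives $|r|+|w|\leq C_1(\ell+|t|)^{k+2}$, and (i) follows. Let $\mathcal T$ be the tube
\[
|r|+|w|\leq(C_1+1)(\ell+|t|)^{k+2},\qquad K_0\ell\leq|t|\leq\ell_*.
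\]
Given $\eps_0>0$, Taylor's formula shows that for $K_0$ large and $\ell_*$ small,
\begin{equation}\label{mono}
|F-\kappa t^k|\leq\eps_0|\kappa t^k|,\qquad|\p_tF|\leq(k+\eps_0)|\kappa||t|^{k-1}\qquad\text{in }\mathcal T.
\end{equation}
We will take $K\geq K_0$. This gives the first claim in (ii).

\emph{Step 2: energy.} Suppose that $\kappa t^k<0$. For any $\delta$-path in $\mathcal T$ define
\[
e=\tfrac12\zeta^2-\int_0^rF(t,s,w)\,ds+C_2\delta .
\]
This function is continuous at reflections. Since $r\geq-\delta$, we can choose $C_2$ so that
\[
e\geq\tfrac12\zeta^2+(1-\eps_0)|\kappa t^kr|+\delta.
\]
We have $\dot e=-\int_0^r\p_tF\,ds+O(r^2+\delta)$. By \eqref{mono}, for $\eps_0$ and $\ell_*$ small,
\begin{equation}\label{energy}
|\dot e|\leq(k+1)\,e/|t|.
\end{equation}
For the path $\rho$, Step 1 gives $e\leq C\ell^{2k+2}$ at $|t|=K_0\ell$. Hence $e\leq C\ell^{k+1}|t|^{k+1}$ on $J$, with $C$ independent of $K$. This completes the proof of (ii), and it also gives
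\begin{equation}\label{slow}
|\zeta|\leq CK^{-1/2}|t|^{k+1}\qquad\text{on }J.
\end{equation}

\emph{Step 3: reduction of (iii).} Let $J'$ be the largest initial subinterval of $J$ on which $|r-r'|+|w-w'|\leq\ell^{k+2}$. Both paths lie in $\mathcal T$ there. It is enough to prove that
\begin{equation}\label{goal}
d\leq C\ell^{-N_0}\delta^{1/4}\qquad\text{on }J',
\end{equation}
with $C$ and $N_0$ independent of $N$. Indeed, for large $N$ the right side is at most $\delta^{1/8}<\ell^{k+2}$, and then $J'=J$.

If $\kappa t^k>0$, then \eqref{goal} follows from Lemma~\ref{one}. Let $\kappa t^k<0$. The energies of the two paths differ initially by $O(\delta)$, and by \eqref{energy} each changes by a factor of at most $\ell^{-k-1}$. If $e\leq\delta^{1/2}$ initially, then both paths satisfy $|r|+|\zeta|\leq C\ell^{-2k-1}\delta^{1/4}$. Integrating the equation for $w$, we obtain \eqref{goal}. Otherwise, both paths satisfy
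\[
|\zeta|\geq v_0:=c\,\ell^{(k+1)/2}\delta^{1/4}\qquad\text{whenever }|r|\leq v_0^2,
\]
and $\delta\leq v_0^3$ if $N$ is large. We treat this case next.

\emph{Step 4: many reflections.} Let $t_1$ be as in the proof of Lemma~\ref{one}, so that \eqref{entry} holds. By the argument given there, after a further time $C\delta/|\zeta(t_1)|$ both paths have $\zeta>0$, while still $|r|\leq C\delta$. Record the data $(t,\zeta,w)$ of $\rho$ at this time and just after each later reflection. Denote them by $(s_i,v_i,w_i)$, and put $y_i=(s_i,\log v_i,w_i)$, $i\geq0$. Define $y_i'$ in the same way from $\rho'$.

Let $\mathcal P$ be the exact bounce map. It starts \eqref{model} from $r=0$ with data $(t,\log v,w)$, and returns the data just after the next reflection. To estimate it near $y_i$, apply \eqref{scale} at $(s_i,w_i)$ with $\sigma=|s_i|$. By (i) and \eqref{mono}, the new coefficients lie in a bounded family independent of $K$, and $\hat F\leq-c$ near the origin. After a time $s$, a flight with initial speed $\hat v$ has height
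\[
\hat r=s\big(\hat v+\tfrac12s\hat F(\hat t,0,\hat w)+O(s^2)\big),
\]
and the bracket is a smooth function. By the implicit function theorem, the flight time is smooth in $(\hat t,\hat v,\hat w)$ and equals $2\hat v/|\hat F|+O(\hat v^2)$. The return speed is then smooth and equals $\hat v+O(\hat v^2)$. Consequently, for $(\hat t,\hat v,\hat w)$ in a fixed neighbourhood of the origin,
\begin{equation}\label{bounce}
\mathcal P(\hat t,\log\hat v,\hat w)=(\hat t,\log\hat v,\hat w)+\hat v\,\mathcal Q(\hat t,\hat v,\hat w),
\end{equation}
with $\mathcal Q$ bounded in $C^1$. We fix $K$ so large that, by \eqref{slow}, $\hat v_i=v_i|s_i|^{-k-1}$ lies well inside this neighbourhood. By \eqref{bounce}, the Lipschitz constant of $\mathcal P$ on a ball of fixed radius about $y_i$ is at most $1+C\hat v_i$ in the norm
\[
\|(t,u,w)\|_i=|t|\,|s_i|^{-1}+|u|+|w|\,|s_i|^{-k}.
\]

Between reflections a $\delta$-path stays within $C\delta$ of the exact flight. The height of this flight is concave in time, and its slopes at the two ends are at least $cv_0$ in absolute value. Since $\delta\leq v_0^3$, the time, speed and $w$-coordinate of the next reflection differ from the exact ones by $O(\delta/v_0)$. In particular $s_{i+1}-s_i$ is comparable to $\hat v_i|s_i|$, so the norms with indices $i$ and $i+1$ agree up to a factor $1+C\hat v_i$.

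Put $D_i=\|y_i-y_i'\|_i$ and $\delta'=\delta v_0^{-2}\ell^{-k-1}$. We have shown that $D_0\leq C\delta'$ and that
\[
D_{i+1}\leq(1+C\hat v_i)D_i+C\delta'
\]
as long as $D_i$ is smaller than a fixed constant. There are at most $C/v_0$ reflections, and
\[
\sum_i\hat v_i\leq C\int_J\frac{dt}{|t|}\leq C\log\frac1\ell .
\]
Hence $D_i\leq\delta'':=C\ell^{-C}\delta v_0^{-3}$ for all $i$. This is of the form $C\ell^{-N_0}\delta^{1/4}$, and it is small for large $N$, which justifies the iteration.

Thus corresponding reflections occur within time $C\delta''$ of each other, and an unmatched last reflection occurs within time $C\delta''$ of the end of $J'$. On these short intervals $d\leq C\delta''$ by \eqref{dist}. On the remaining intervals the same bound follows from Gronwall's inequality. This proves \eqref{goal}.
\end{proof}

The tangency itself is handled by induction on its order.

\begin{lem}\label{induct}
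For each $k\geq-1$, each bounded family $\mathcal F$ and each $R\geq1$, there are $C,\alpha,\delta_0>0$ with the following property. Let $\delta\leq\delta_0$, and let $\rho$ be a $\delta$-path along which $|t|+|\rho|\leq R$ and
\begin{equation}\label{type}
|r|+|\zeta|+\sum_{0\leq i\leq k}|F_i(t,w)|\geq1/R.
\end{equation}
If $\rho'$ is a $\delta$-path with $d\leq\delta$ initially, then $d\leq C\delta^\alpha$ at all times.
\end{lem}

\begin{proof}
We may cut the time interval into a bounded number of short pieces, replacing $\delta$ by $C\delta^\alpha$ after each piece. If $k=-1$, then on each piece both paths satisfy $r\geq c$, or both satisfy $|\zeta|\geq c$. Gronwall's inequality or Lemma~\ref{one} applies.

Let $k\geq0$. Apply Lemma~\ref{outer} with $c_0=1/(4R\,k!)$ and radius $R+1$, decreasing $\ell_*$ if necessary. Consider a piece $I$ of length at most $\ell_*$. Translate time so that the minimum $\lambda_0$ of $\lambda$ along $\rho$ on $I$ is attained at $t=0$. If $\lambda_0\geq\ell_*$, then \eqref{type} holds with $k-1$ and a larger $R$, and we use the induction hypothesis. Otherwise $|F_k(0,w(0))|\geq1/(2R)$. Put $\ell=\max(\lambda_0,\delta^c)$, where $0<c\leq1/N$ is fixed below. By Lemma~\ref{outer}(iii), $d\leq\delta^{1/8}$ on the part of $I$ where $t\leq-K\ell$. We distinguish two cases.

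Suppose that $\ell=\lambda_0$. On $|t|\leq K\ell$ apply \eqref{scale} at $(0,w(0))$ with $\sigma=\ell$. The rescaled coefficients form a bounded family, and the rescaled path is bounded by Lemma~\ref{outer}(i). Along it $\hat\lambda\geq1$, so \eqref{type} holds with $k-1$. If $c$ is small, the rescaled errors and initial distance are at most $\ell^{-k-2}\delta^{1/8}\leq\delta^{1/16}$. The induction hypothesis gives $d\leq\delta_1:=C\delta^{\alpha'/16}$ for $|t|\leq K\ell$, where $\alpha'$ does not depend on $c$. We decrease $c$ so that $\delta_1\leq\ell^N$ for small $\delta$. Then Lemma~\ref{outer}(iii), with $\delta_1$ in place of $\delta$, gives $d\leq\delta_1^{1/8}$ for $t\geq K\ell$.

Suppose that $\ell=\delta^c$. Since $r$, $|\zeta|$ and $w$ are Lipschitz, both paths satisfy $\lambda(0)\leq\ell':=C\ell^{1/(k+2)}$, and $d\leq C\ell'$ for $-K\ell\leq t\leq K\ell'$. Apply Lemma~\ref{outer}(ii) to each path with $\ell'$ in place of $\ell$. The two values of $\kappa$ have the same sign. For $t\geq K\ell'$, either $F>0$ along both paths and Lemma~\ref{one} applies, or $|r|+|\zeta|\leq C\ell'^{1/2}$ along both paths and we integrate the equation for $w$. In either case $d\leq C\ell'^{1/2}$, which is a positive power of $\delta$.
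\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
Cut $I$ into a bounded number of short pieces. On each piece the rays stay away from the boundary, where Gronwall's inequality applies, or they stay in one of finitely many boundary charts. There they are $C\delta$-paths of \eqref{model}, and the two versions of $d$ are comparable. Since $F_i=Y_0^iF(0,\cdot)$, Hypothesis~\ref{h1} and compactness give \eqref{type} for some fixed $k$ and $R$. Lemma~\ref{induct} yields $d\leq\delta_1:=C\delta^\alpha$, and we may assume that $\delta_1\geq\delta$.

The integrand in \eqref{action} is at most $C\|b\|_{C^1}(\delta_1+|\zeta|1_{\{|r|\leq\delta_1\}})$. Cut $I$ into intervals of length $\delta_1^{1/2}$. If $|\zeta|\leq2\delta_1^{1/2}$ somewhere on such an interval, then $|\zeta|\leq C\delta_1^{1/2}$ on all of it. If not, and if the interval meets $\{|r|\leq\delta_1\}$, then $r$ is monotone on at most two subintervals, with $|\dot r|\geq|\zeta|/2$. In both cases the interval contributes at most $C\|b\|_{C^1}\delta_1$ to the integral. Summing, we obtain \eqref{action} with $\alpha/2$ in place of $\alpha$.
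\end{proof}

\section{An Egorov theorem with a power remainder}\label{s:egorov}

Let $\Op$ be the Weyl quantization on $\R^n$ with small parameter $h$, see \cite{Z}. Functions on $\Omega$ are extended by zero, and $H^s_h$ denotes the semiclassical Sobolev spaces. Symbols $a(x,\xi)$ are real and supported in a fixed compact set. The remainder estimates of the calculus used below, including the sharp G\aa rding inequality, involve at most $N_0=N_0(n)$ derivatives of the symbols. In this section we fix
\[
N=2N_0+5,\qquad\eps=\frac1{4N+4},\qquad L=h^{-\eps},\qquad\varrho=h^{2\eps},
\]
so that $h^{1/2}L\varrho^{-N}=\varrho L=h^\eps$. Let $\Pi$ be the spectral projection of $A$ on $[h^{-1}-L,h^{-1}+L]$.

\begin{prop}\label{egorov}
Suppose that Hypothesis~\ref{h1} holds. There is $0<\beta<\eps$ such that for each small $h$ there is a symbol $m_h$ with
\[
\|\Pi(G-\Op(m_h))\Pi\|\leq Ch^\beta,\qquad\sup|m_h|\leq C,\qquad\|m_h\|_{C^N}\leq Ch^{-\eps/2}.
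\]
The constants are uniform for $\chi$ in a bounded set of smooth weights supported in $0\leq t\leq T$.
\end{prop}

The proof uses three lemmas. Let $u_0=\Pi u_0$ have norm one, and set
\[
u(t)=e^{-ithA^2/2}u_0,\qquad\mu_t(a)=(\Op(a)u(t),u(t)),\qquad\mathsf n=h\p_ru|_{\p\Omega},\qquad P=-h^2\Delta-1.
\]
Fix a radial function $\varsigma\in C_c^\infty(\{\frac12<|\xi|<2\})$ with values in $[0,1]$ that equals one near $|\xi|=1$. We call an operator \emph{admissible} if it is a sum of terms of the following kinds:
\begin{itemize}
\item $\psi\Op(a)\psi'$ with $\psi,\psi'\in C_c^\infty(\Omega)$;
\item $B_i(hD_r)^i$ with $i\leq2$, where $B_i$ is a compactly microlocalized pseudodifferential operator on $\p\Omega$, smooth in $r$ and supported in the collar;
\item semiclassical differential operators of order at most two.
\end{itemize}

\begin{lem}\label{wigner}
Uniformly in $t$ we have $\|\mathsf n\|^2_{L^2(\p\Omega)}\leq CL$, and:
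\begin{itemize}
\item[(i)] If $a=0$ on $\Sigma$, then $|\mu_t(a)|\leq Ch^{1/2}L\|a\|_{C^{N_0+1}}$.
\item[(ii)] If $a\leq c$ on $\Sigma$, where $c\geq0$, then $\mu_t(a)\leq c+Ch^\eps\|a\|_{C^{N_0+1}}$.
\item[(iii)] If $B$ is admissible with principal symbol $b$, then $(Bu,u)_{L^2(\Omega)}=\mu_t(\varsigma^2b)+O(h^{1/2}L)$. The constant is linear in the $C^{N_0}$ norms of the symbols of $B$.
\end{itemize}
\end{lem}

\begin{proof}
In $\Omega$ we have $\|Pu\|\leq3hL$ and $\|h\nabla u\|\leq2$. Rellich's identity gives
\[
\|\mathsf n\|^2\leq C\big(\|u\|^2+\|h\nabla u\|^2+h^{-1}\|Pu\|\,\|h\nabla u\|\big)\leq CL.
\]
On $\R^n$, the distribution $Pu$ has the additional term $-h\mathsf n\,\delta_{\p\Omega}$. By the trace inequality,
\begin{equation}\label{quasi}
\|Pu\|_{H_h^{-1}(\R^n)}\leq Ch^{1/2}L,\qquad\text{and hence}\qquad\|(1-\varsigma(hD))u\|_{H^1_h(\R^n)}\leq Ch^{1/2}L.
\end{equation}

For (i), write $a=\varsigma(\xi)a(x,\xi/|\xi|)+(|\xi|^2-1)a'$. The first term vanishes for $x\in\overline\Omega$, so its left quantization contributes zero, and the two quantizations differ by $O(h)$. The second term contributes $(Pu,\Op(a')u)+O(h)$, and we use \eqref{quasi}.

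For (ii), multiply $a$ by a cut-off that equals one on $\Sigma$ and is supported within distance $\varrho$ of $\Sigma$. By (i) this changes $\mu_t(a)$ by $O(h^\eps\|a\|_{C^{N_0+1}})$. The new symbol is at most $c+C\varrho\|a\|_{C^1}$ everywhere, and the sharp G\aa rding inequality applies.

For (iii), since $u\in H^1_0(\Omega)$, one integration by parts identifies $(Bu,u)_{L^2(\Omega)}$ with the pairing of $Bu\in H_h^{-1}(\R^n)$ and $u\in H^1_h(\R^n)$. By \eqref{quasi} we may replace $u$ by $\varsigma(hD)u$ in this pairing. Finally, $\varsigma(hD)B\varsigma(hD)$ is pseudodifferential with principal symbol $\varsigma^2b$.
\end{proof}

Next we show that $\mu_t$ is transported along the rays, in the sense of an inequality.

\begin{lem}\label{transport}
Let $a(t,x,\xi)$ be smooth and vanish for $t\geq T+1$. Suppose that
\begin{equation}\label{sign}
a(t,\rho)\leq a(t,\mathcal R\rho)\qquad\text{for }\rho\in\Sigma\text{ with }r=0,\ \zeta>0.
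\end{equation}
Then
\[
\mu_0(a(0))+\int_0^{T+1}\mu_t\big((\p_t+H)a\big)\,dt\geq-Ch^\eps\|a\|_{C^N}.
\]
\end{lem}

\begin{proof}
Using a cut-off in $r$, write $a=a^\circ+a^\p$ near $\overline\Omega$, where $a^\circ$ is supported over $\Omega$ and $a^\p$ is supported over the collar. By Whitney's theorem on even functions \cite{W},
\[
a^\p=a_e(\zeta^2)+\zeta a_o(\zeta^2),
\]
where the other variables are suppressed. The $C^m$ norms of $a_e$ and $a_o$ are bounded by $C\|a\|_{C^{2m+1}}$. Extend $a_e$ and $a_o$ to negative arguments with the same bounds, and then multiply by a cut-off that equals one on $[0,\infty)$ and vanishes on $(-\infty,-\varrho]$. Put
\[
a_0=a_e(1-q(r,z)),\qquad a_1=a_o(1-q(r,z)),\qquad\tilde a=a^\circ+a_0+a_1\zeta .
\]
The symbols $a_0,a_1$ are tangential and compactly supported, and their derivatives of order at most $N_0+2$ are $O(\varrho^{-N}\|a\|_{C^N})$. On $\Sigma$ we have $\tilde a=a$ and $H\tilde a=Ha$, because $H$ is tangent to $|\xi|=1$. At $r=0$, condition \eqref{sign} gives $a_1\leq0$ where $q\leq1$. Hence $a_1\leq C\varrho\|a\|_{C^N}$ on all of $r=0$.

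Let $B(t)=B^\circ+B_0+B_1hD_r$ be an admissible quantization of $\tilde a$. As $\p_tu=-\frac i{2h}(P+1)u$, and as $Bu=-iB_1\mathsf n$ on $\p\Omega$, Green's formula gives
\begin{equation}\label{green}
\frac d{dt}(Bu,u)_{L^2(\Omega)}=\Big(\big(\p_tB+\tfrac i{2h}[P,B]\big)u,u\Big)_{L^2(\Omega)}+\tfrac12(B_1\mathsf n,\mathsf n)_{L^2(\p\Omega)}.
\end{equation}
The operator in the first term on the right is admissible, with principal symbol $(\p_t+H)\tilde a$. By Lemma~\ref{wigner}(iii) and (i), this term equals $\mu_t((\p_t+H)a)$, and $(Bu,u)$ equals $\mu_t(a)$, up to errors $O(h^\eps\|a\|_{C^N})$. By the sharp G\aa rding inequality on $\p\Omega$, the real part of the last term is at most
\[
C(\varrho+h\varrho^{-N})\|a\|_{C^N}\|\mathsf n\|^2\leq Ch^\eps\|a\|_{C^N}.
\]
It remains to take real parts in \eqref{green} and integrate in time.
\end{proof}

Proposition~\ref{stab} enters through the construction of test symbols for Lemma~\ref{transport}.

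\begin{lem}\label{sub}
Let $b(t,x,\xi)$ be real, smooth and compactly supported, with $b=0$ for $t\notin[0,T]$. For each small $\delta$ there is a smooth $a$, vanishing for $t\geq T+1$ and satisfying \eqref{sign}, such that
\[
\sup|a|\leq C,\qquad\|a\|_{C^N}\leq C\delta^{-N},\qquad(\p_t+H)a+b\leq C\delta^\alpha\quad\text{on }[0,T+1]\times\Sigma.
\]
Moreover, for every $\delta$-ray $\rho(t)$ with $\rho(0)\in\Sigma$,
\begin{equation}\label{value}
\Big|a(0,\rho(0))-\int_0^Tb(t,\rho(t))\,dt\Big|\leq C\delta^\alpha.
\end{equation}
\end{lem}

\begin{proof}
On the open set where $-1<t<T+2$, $r>-\delta$ and $\frac13<|\xi|<3$, define
\[
V(t,\rho)=\sup\int_t^{T+2}b(s,\rho(s))\,ds,
\]
the supremum being taken over the $\delta$-rays that start from $\rho$ at time $t$. This function is bounded and vanishes for $t\geq T$. Concatenation of rays shows two things:
\begin{itemize}
\item[(a)] $V(t,\rho(t))+\int^tb(s,\rho(s))\,ds$ is non-increasing along the integral curves of any smooth vector field within $\delta$ of $H$;
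\item[(b)] $V(t,\rho)\leq V(t,\mathcal R\rho)$ when $|r|<\delta$ and $\zeta>0$.
\end{itemize}
By \eqref{action}, every ray in the supremum attains it up to $C\delta^\alpha$, and $V$ oscillates by at most $C\delta^\alpha$ on balls of radius $\delta$. Here, to compare two initial times, we follow the earlier ray up to the later time, which moves it by $O(\delta)$ in $d$. All these properties pass to the upper semicontinuous envelope of $V$. We replace $V$ by this envelope, which is measurable, and extend it by zero.

Take a finite partition of unity $\psi_j(x)$ near $\overline\Omega$, each member being supported in $\Omega$ or in a boundary chart. Use the coordinates $(t,x,\xi)$ in the first case and $(t,r,\zeta,y,\eta)$ in the second. Let $a_j$ be the convolution of $V$, in these coordinates, with a product mollifier of width $c\delta$. We take the factor $\varphi(\zeta)$ of the mollifier to be even and non-increasing in $|\zeta|$.

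If $c$ is small, a translate of an integral curve of $H$ by a vector of size $c\delta$ is one of the curves in (a). Averaging over the translates, we obtain $(\p_t+H)a_j+b\leq C\delta$ on $\Sigma$. By (b), the function $o=V-V\circ\mathcal R$ is odd in $\zeta$ and non-positive for $\zeta>0$, when $|r|<\delta$. For $\zeta>0$,
\[
(\varphi*o)(\zeta)=\int_0^\infty\big(\varphi(\zeta-\zeta')-\varphi(\zeta+\zeta')\big)o(\zeta')\,d\zeta'\leq0,
\]
so that $a_j$ satisfies \eqref{sign}.

Set $a=\varsigma\sum_j\psi_ja_j$. On $\Sigma$ we have $|a_j-V|\leq C\delta^\alpha$, which gives \eqref{value}. Since $\sum_jH\psi_j=0$,
\[
(\p_t+H)a+b\leq C\delta+\sum_j(H\psi_j)(a_j-V)\leq C\delta^\alpha\qquad\text{on }\Sigma.
\]
The remaining claims are immediate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{egorov}]
We first show that
\begin{equation}\label{reduce}
(Gu_0,u_0)=\int_0^T\mu_t(b)\,dt+O(h^\eps)
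\end{equation}
for a smooth $b$ that does not depend on $h$ or $u_0$. On the range of $\Pi$,
\[
e^{-ithA^2/2}=e^{it/2h}S(t)(1+O(hL^2)),\qquad A^{-1}=h(1+O(hL)).
\]
For \eqref{int}, extend $\chi$ smoothly to $\R^n$ with compact support. Then \eqref{reduce} follows from Lemma~\ref{wigner}(iii) with $b=\varsigma^2\chi$.

For \eqref{bd}, the bound on $\mathsf n$ in Lemma~\ref{wigner} gives $(Gu_0,u_0)=\int(\chi\mathsf n,\mathsf n)\,dt+O(hL^3)$. Extend $\chi|_{\p\Omega}$ to a function $\tilde\chi$ supported in the collar and in $0\leq t\leq T$. Apply \eqref{green} with $B=\tilde\chi hD_r$ and integrate in time. By Lemma~\ref{wigner}(iii), we obtain \eqref{reduce} with $b=-2\varsigma^2(\p_t+H)(\tilde\chi\zeta)$.

Now let $\delta=h^{\eps/2N}$ and $\beta=\min(\alpha,1)\eps/2N$. Let $a^\pm$ be given by Lemma~\ref{sub} for $\pm b$. By Lemma~\ref{wigner}(ii) and Lemma~\ref{transport},
\[
\pm\int_0^T\mu_t(b)\,dt\leq-\int_0^{T+1}\mu_t\big((\p_t+H)a^\pm\big)\,dt+Ch^\beta\leq\mu_0(a^\pm(0))+Ch^\beta.
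\]
By \eqref{value}, $a^+(0)+a^-(0)\leq Ch^\beta$ on $\Sigma$, and so $\mu_0(a^-(0))\leq-\mu_0(a^+(0))+Ch^\beta$. With $m_h=a^+(0)$ we conclude that
\[
|((G-\Op(m_h))u_0,u_0)|\leq Ch^\beta .
\]
The operator $\Pi(G-\Op(m_h))\Pi$ is self-adjoint, so this bounds its norm.
\end{proof}

\section{A commutator estimate and proof of the main theorem}\label{s:proof}

Let $\mathcal A$ be the algebra generated by the identity and by the operators $G_a$ with $\supp a\subset[-2,0]\times\overline\Omega$. Its elements are regular. They are carried by $\Sigma_b$, by Lemma~\ref{carried}.

\begin{prop}\label{comm}
Suppose that Hypothesis~\ref{h1} holds. There is $\beta'>0$ such that $[G,B]$ maps $\cH^s$ to $\cH^{s+\beta'}$ for all $B\in\mathcal A$ and all $s\in\R$.
\end{prop}

\begin{proof}
We first take the commutator with a function $\theta\in C_c^\infty(\R^n)$. Let $j$ be large, $h=1/j$ and $|k-j|\leq L/2$. For $f=E_kf$ we have $\theta f\in\cH^2$ and
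\[
\|(A^2-h^{-2})\theta f\|\leq Ch^{-1}\langle j-k\rangle\|f\|.
\]
On the range of $I-\Pi$ we have $|A^2-h^{-2}|\geq L/h$. Therefore
\[
\|(I-\Pi)\theta E_k\|\leq C\langle j-k\rangle/L,\qquad\|E_j\theta(I-\Pi)\|\leq C/L.
\]
Let $Q=\Op(m_h)$ be given by Proposition~\ref{egorov}. The bounds on $m_h$ imply that $\|Q\|\leq C$ and $\|[Q,\theta]\|\leq Ch^{1/2}$. Up to errors of norm $C\langle j-k\rangle h^\beta$,
\[
E_j[G,\theta]E_k\approx E_j(G\Pi\theta-\theta\Pi G)E_k\approx E_j(Q\Pi\theta-\theta\Pi Q)E_k\approx E_j[Q,\theta]E_k\approx0.
\]
Hence
\begin{equation}\label{blocks}
\|E_j[G,\theta]E_k\|\leq C\langle j-k\rangle\langle j\rangle^{-\beta}.
\end{equation}
This is trivially true when $|k-j|>L/2$ or $j$ is bounded, so it holds for all $j$ and $k$.

By the Leibniz rule it is enough to consider $B=G_a$. We have
\[
[G,G_a]=\int_{-2}^0S(-\tau)\,[S(\tau)GS(-\tau),a(\tau,\cdot)]\,S(\tau)\,d\tau .
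\]
Here $S(\tau)GS(-\tau)$ is the Gramian with weight $\chi(\cdot+\tau)$, which is supported in $0\leq t\leq T+2$. Thus \eqref{blocks}, applied with $T+2$ in place of $T$, gives the same bound for $[G,G_a]$. This operator is also regular. Taking the geometric mean with the bound of Lemma~\ref{band}, we get
\[
\|E_j[G,G_a]E_k\|\leq C_M\langle j\rangle^{-\beta/2}\langle j-k\rangle^{-M}\qquad\text{for all }M.
\]
Schur's test proves the claim with $\beta'=\beta/2$.
\end{proof}

The algebra $\mathcal A$ contains enough cut-offs to replace the pseudodifferential ones.

\begin{lem}\label{cutoff}
Let $Z\subset\mathcal W\subset\Sigma_b$, with $Z$ compact and $\mathcal W$ open. There is $B\in\mathcal A$ such that $B$ is carried by a compact subset of $\mathcal W$, and $I-B$ is carried by a compact set disjoint from $Z$.
\end{lem}

\begin{proof}
Note that a product is carried by the intersection of the carriers, and a sum by their union. Let $\rho\in Z$ and $\rho'\notin\mathcal W$. A point of $\Sigma_b$ is determined by the position and left derivative of its ray at $t=0$. Hence $\gamma_\rho(t_1)\neq\gamma_{\rho'}(t_1)$ for some $t_1\in(-1,0)$. Take $a=\psi(t)\theta(x)$, where $\int\psi=1$ and $\psi$ is supported very near $t_1$, while $\theta=1$ near $\gamma_\rho(t_1)$ and $\theta=0$ near $\gamma_{\rho'}(t_1)$. Then $I-G_a=G_{\psi(1-\theta)}$. By Lemma~\ref{carried}, $G_a$ is carried away from $\rho'$ and $I-G_a$ is carried away from $\rho$.

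By compactness of $\Sigma_b\setminus\mathcal W$, a finite product $B_\rho$ of such operators is carried by a compact subset of $\mathcal W$. The operator $I-B_\rho$ is a sum of products that each contain a factor $I-G_a$, so it is carried away from $\rho$. By compactness of $Z$ we can take $B=I-\prod_i(I-B_{\rho_i})$ for finitely many $\rho_i\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) Let $v=G^{-1}f$. Lemma~\ref{carried} gives $\WF(f)\subset\WF(v)$. Put $\mathcal W=\Sigma_b\setminus\WF(f)$. We claim that for every integer $m\geq0$,
\[
Bv\in\cH^{m\beta'}\quad\text{for all }B\in\mathcal A\text{ that are carried by a compact subset of }\mathcal W.
\]
This is clear for $m=0$. Assume it for $m$, and let $B$ be carried by a compact set $Z\subset\mathcal W$. Let $B'$ be given by Lemma~\ref{cutoff} for $Z$ and $\mathcal W$. Then
\[
GBv=Bf+[G,B](I-B')v+[G,B]B'v.
\]
The first two terms on the right have empty wave front set, and so they lie in $\cH^\infty$. The third lies in $\cH^{(m+1)\beta'}$, by the induction hypothesis and Proposition~\ref{comm}. Since $G^{-1}$ is regular, $Bv\in\cH^{(m+1)\beta'}$. This proves the claim.

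Given $\rho\in\mathcal W$, apply Lemma~\ref{cutoff} with $Z=\{\rho\}$. Then $Bv\in\cH^\infty$ and $\rho\notin\WF((I-B)v)$. Hence $\rho\notin\WF(v)$.

(ii) By Lemma~\ref{band}, equation \eqref{hum} gives
\begin{equation}\label{decouple}
\phi_+=-G^{-1}g_+,\qquad\overline{\phi_-}=-G^{-1}\overline{g_-}\qquad\text{modulo }\cH^\infty.
\end{equation}
The waves $S(t)\phi_+$ and $S(-t)\phi_-$ have their wave front sets in opposite halves of the characteristic set, and the same is true of the two parts of $u_\circ$. Thus (i) gives $\WF_b(U_*)=\WF_b(u_\circ)$. The factors $A^{\pm1}$ that appear for \eqref{bd} do not change wave front sets. Finally, $u_*-u_\circ$ vanishes for $t<0$, and it has source $\chi U_*$ or boundary value $\chi\p_\nu U_*$. Theorem~\ref{ms} gives $\WF_b(u_*)\subset\WF_b(u_\circ)$.

(iii) Let $v=S(t)f_++S(-t)f_-$ with $f_\pm\in L^2(\Omega)$. We claim that $v\in H^s_{loc}(\cO)$ if and only if, for each compact $\cO'\subset\cO$, both $f_+$ and $\overline{f_-}$ have the form
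\begin{equation}\label{split}
f_1+f_2,\qquad f_1\in\cH^s,\qquad\WF(f_2)\cap Z=\emptyset,
\end{equation}
where $Z$ is the compact set of those $\rho$ whose ray meets $\cO'$. The condition is sufficient, since $S(t)f_1$ is locally in $H^s$ and $S(t)f_2$ is smooth near $\cO'$.

Conversely,\[
G_af_+=\int S(-t)(av)(t)\,dt\qquad\text{modulo }\cH^\infty.
\]
If $v\in H^s_{loc}(\cO)$ and $\supp a\subset\cO$, the integral lies in $\cH^s$. This follows from integration by parts in $t$ when $s$ is an integer, and from interpolation in general. As in Lemma~\ref{cutoff}, there are finitely many weights $a_i$ supported in $\cO$ such that $B=\prod_i(I-G_{a_i})$ is carried away from $Z$. Then $f_1=(I-B)f_+$ and $f_2=Bf_+$ satisfy \eqref{split}. For $\overline{f_-}$ we apply this to $\overline v$.

By (i) and Lemma~\ref{band}, both $G$ and $G^{-1}$ preserve the form \eqref{split}. Together with \eqref{decouple}, this proves (iii).
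\end{proof}

\begin{proof}[Proof of Corollary~\ref{galerkin}]
The matrices $\mathbf G_\Lambda=P_\Lambda\mathbf GP_\Lambda+I-P_\Lambda$ are positive definite and regular, uniformly in $\Lambda$. With $\phi=(\phi_+,\phi_-)$, Galerkin orthogonality gives
\[
\varphi(A/\Lambda)(\phi^\Lambda-\phi)=\varphi(A/\Lambda)\,\mathbf G_\Lambda^{-1}P_\Lambda\mathbf G\,(I-P_\Lambda)\phi.
\]
The outer factors have spectral supports at distance at least $c\Lambda$. By Lemma~\ref{band} and its proof, the right side is $O(\Lambda^{-\infty})$ in $L^2$. It remains to compare $U_*$ with $\varphi(A/\Lambda)U_*=\varphi(D_t/\Lambda)U_*$.

Let $\psi\in C_c^\infty(\cO)$ equal one near $\cO'$. By Theorem~\ref{main}(iii) we have $\psi U_*\in H^s$, so $(1-\varphi(D_t/\Lambda))\psi U_*=O(\Lambda^{-s})$ in $L^2$. The function $\varphi(D_t/\Lambda)(1-\psi)U_*$ is $O(\Lambda^{-\infty})$ in $L^2(\cO')$, because the convolution kernel decays rapidly and $U_*\in L^\infty(\R;L^2(\Omega))$.
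\end{proof}

\section{Further remarks}\label{s:remarks}

\subsection{H\"older continuity of the generalized flow}

The proof of Theorem~\ref{main} does not require us to compare $\delta$-rays with true rays, but the comparison is instructive. By Proposition~\ref{stab}, the $\delta$-rays from a point $\rho\in\Sigma$ converge in $d$ as $\delta\to0$. The limit is a straight line where $r>0$, and it reflects once at each boundary point with $\zeta\ne0$.

Consider a time at which $r=\zeta=0$ on the limit curve. If $F>0$ there, then on a short interval all jumps of a $\delta$-ray except the first have total size $O(\delta)$, so the limit is straight near that time. If $F<0$, the energy in the proof of Lemma~\ref{outer} satisfies $|\dot e|\leq Ce$, so $r=\zeta=0$ nearby. If $F=0$, then $|\zeta|$ has derivative zero at that time. In all three cases $\dot z=Y_0$ at that time. These properties define a generalized bicharacteristic \cite[Section 24.3]{H}.

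Hence, under Hypothesis~\ref{h1}, the generalized flow is H\"older continuous for $d$ on bounded time intervals. By \eqref{value}, the symbol $m_h$ of the interior Gramian equals $\int\chi(t,\gamma_\rho(t))\,dt+O(h^\beta)$ on $\Sigma$.

\subsection{Concluding remarks}

Theorem~\ref{main} shows that the region where the HUM control is singular can be read off from a single uncontrolled solution, before any control is computed. Corollary~\ref{galerkin} turns this into a local error estimate for a spectral method. We have not proved such an estimate for the finite element methods of \cite{BFO,BFMO}, where numerical dispersion must also be taken into account.

Two assumptions deserve comment. First, the weight $\chi$ is smooth in time, as in \cite{DL,LN,BFMO}. This is what makes $G'$ smoothing, and our proof does not cover the sharp time window used in \cite{BFO}. Second, Hypothesis~\ref{h1} is the one made in the conjecture. Without it generalized bicharacteristics need not be unique \cite[Section 24.3]{H}, and we do not know what should replace Theorem~\ref{main}. Finally, we have not tried to optimize the exponents $\alpha$ and $\beta$, since any positive value suffices for the main theorem.

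\end{document}
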